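\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\iid}{i.i.d.}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Finitary isomorphism is a complete analytic equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over every countably infinite group, finitary isomorphism of finite-valued processes is a complete analytic equivalence relation. This is already the case for finitary factors of \iid\ processes which are all measure-theoretically isomorphic to one given \iid\ process. Thus a classification problem that was once conjectured to be solved by entropy alone is as hard as any analytic classification problem. We also show that the processes finitarily isomorphic to a given \iid\ process form a non-Borel set, and that over $\Z$ so do the processes which factor finitarily onto it. This answers two questions of Austin.
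\end{abstract}

\maketitle

\section{Introduction}

Ornstein~\cite{Orn} proved that factors of \iid\ $\Z$-processes are classified up to isomorphism by their entropy. Keane and Smorodinsky~\cite{KS} showed that between the finite-valued \iid\ processes themselves the isomorphism can be made finitary. Rudolph~\cite{Rud} then asked, and Smorodinsky~\cite{Smo} conjectured, that entropy likewise classifies the finitary factors of \iid\ processes up to finitary isomorphism. Gabor~\cite{Gab} found a counterexample. On the other hand, Meyerovitch and Spinka~\cite{MS} showed that the conjecture is nearly true: over any countable amenable group, a countable-valued finitary factor of an \iid\ process becomes finitarily isomorphic to an \iid\ process once a suitable process of arbitrarily small entropy is joined to it.

This leaves open what the classification actually is. We show that it is as complicated as it could possibly be. Recall that an analytic equivalence relation is \textbf{complete} if every analytic equivalence relation is Borel reducible to it (see Section~\ref{sec:defs}).

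\begin{thm}\label{thm:main}
Let $\Gamma$ be a countably infinite group and let $U$ be a non-trivial finite-valued \iid\ $\Gamma$-process. There is a finite alphabet $\cA$ with the following property. For every analytic equivalence relation $E$ on a Polish space, there is a Borel map $x\mapsto X^x$ into the space of $\cA$-valued $\Gamma$-processes such that:
\begin{enumerate}[(i)]
\item Each $X^x$ is a finitary factor of a finite-valued \iid\ process, and is measure-theoretically isomorphic to $U$.
\item $X^x$ and $X^y$ are finitarily isomorphic if and only if $x\,E\,y$.
\end{enumerate}
In particular, finitary isomorphism of $\cA$-valued $\Gamma$-processes is a complete analytic equivalence relation.
\end{thm}

The theorem appears to be new already for $\Gamma=\Z$. In that case, (ii) also holds with ``each is a finitary factor of the other'' in place of ``finitarily isomorphic''. The relation $E$ may be, for instance, isomorphism of countable graphs, isomorphism of separable Banach spaces, or measure-theoretic isomorphism of all ergodic transformations. Each of these problems is thus faithfully represented inside a class of processes on which Ornstein's theory sees a single point.

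One may still hope to recognize the processes which are finitarily isomorphic to an \iid\ process. Rudolph~\cite{Rud} characterized them over $\Z$ by a rather involved condition, and Meyerovitch and Spinka~\cite[Section~8.1]{MS} raised the problem of finding natural conditions under which a finitary factor of an \iid\ process has this property. Austin asked whether the $\Z$-processes finitarily isomorphic to a given \iid\ process form a Borel set, and whether those which factor finitarily onto it do~\cite[Open Problem~2]{Gab}. The answer to both questions is negative.

\begin{thm}\label{thm:nonborel}
Let $\Gamma$, $U$ and $\cA$ be as in Theorem~\ref{thm:main}. There is a continuous map $R\mapsto X^R$, from trees on $\N$ to $\cA$-valued $\Gamma$-processes satisfying (i), such that $X^R$ is finitarily isomorphic to $U$ if and only if $R$ has an infinite branch. If $\Gamma=\Z$ and $R$ has no infinite branch, then $U$ is not even a finitary factor of $X^R$.

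Consequently, the set of $\cA$-valued processes finitarily isomorphic to $U$ is complete analytic, and hence not Borel. For $\Gamma=\Z$, the same is true of the set of $\cA$-valued processes having $U$ as a finitary factor.
\end{thm}

So no Borel condition can be both necessary and sufficient, even if it is only applied to finitary factors of \iid\ processes. In the measure-theoretic category the very weak Bernoulli property is such a condition.

Anti-classification theorems in ergodic theory go back to Hjorth~\cite{Hjo}, and Foreman, Rudolph and Weiss~\cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation. That relation is induced by an action of a Polish group, and the orbits of Borel actions of Polish groups are Borel sets~\cite[Theorem~15.14]{Kec}. Our two theorems therefore give a strict comparison.

\begin{cor}
Finitary isomorphism is not Borel reducible to the orbit relation of any Borel action of a Polish group, even on the processes satisfying (i). In particular, it is strictly more complex than measure-theoretic isomorphism of ergodic transformations.
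\end{cor}

Let us describe the proof. We alter an \iid\ process at rare places, so that bit strings stored in several distant windows sum to zero far more often than independence allows. If all the windows look typical, then a finitary map can read the strings, and the anomaly cannot be coded away. If even one window is visibly atypical, the anomaly is harmless, because any proper subfamily of the strings is exactly independent. How typical the $k$-th window looks is measured by an integer $s_k$, and a tree prescribes for which sequences $(s_k)$ the anomaly is present. A finitary isomorphism then produces an infinite branch of the tree, whose $k$-th entry records how typical the $k$-th window must be for the map to read it.

Two ideas come from earlier work. Using a long run in a hidden source to give a typical-looking pattern too much probability, and detecting this by a count, is the mechanism of Gabor's example~\cite{Gab}. The encoding of analytic equivalence relations by normal trees is due to Louveau and Rosendal~\cite{LR}, and we use it in the form that Ferenczi, Louveau and Rosendal~\cite{FLR} applied to Banach spaces.

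\subsection{Organization of the paper}
Section~\ref{sec:defs} contains definitions and the background on trees. In Section~\ref{sec:construction} we attach a process $X^T$ to every normal tree $T$. In Section~\ref{sec:positive} we construct finitary codings and isomorphisms for these processes, and in Section~\ref{sec:negative} we recover the projection of $T$ from the finitary isomorphism class of $X^T$. The theorems are deduced in Section~\ref{sec:proofs}. We end with some questions in Section~\ref{sec:open}.

\section{Definitions and notation}\label{sec:defs}

Throughout, $\N=\{1,2,\dots\}$, logarithms are in base $2$, and $\Gamma$ is a countably infinite group with identity $e$. We fix a left-invariant metric $d$ on $\Gamma$ with finite balls (every countable group has one), and write $|g|=d(e,g)$ and $B_r=\{g:|g|\le r\}$.

\step{Processes and finitary maps.}
A \textbf{process} is a random function from $\Gamma$ to a countable discrete alphabet whose law is invariant under left translations. A factor map $\varphi$ defined on a process $X$ is \textbf{finitary} if almost surely there is an $r$ such that $X_{B_r}$ \textbf{determines} $\varphi(X)_e$, meaning that $\varphi(X)_e$ is almost surely constant given the observed pattern. A \textbf{finitary isomorphism} is an isomorphism which is finitary and has a finitary inverse. A \textbf{truncation} of a process is obtained by merging all but finitely many symbols into one.

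We use the following theorem, which combines \cite[Theorem~1.3]{MS} (countable-valued processes taking more than two values) with the theorem of Seward~\cite{Sew} (finite-valued processes).

\begin{thm}\label{thm:iid}
Any two countable-valued \iid\ $\Gamma$-processes whose single-site entropies are equal, positive and finite are finitarily isomorphic.
\end{thm}

We also use the weak law of large numbers in the following form: the averages of a bounded factor of an \iid\ process over finite sets $F\subset\Gamma$ converge in probability to the mean as $|F|\to\infty$. This holds because the covariances tend to zero at infinity.

\step{Borel reducibility.}
For finite $\cA$, we identify $\cA$-valued processes with their laws, which form a compact metrizable space $\cM(\cA)$ in the weak* topology. An equivalence relation $E$ is \textbf{Borel reducible} to $E'$ if there is a Borel map $f$ such that $x\,E\,y$ if and only if $f(x)\,E'\,f(y)$. We refer to~\cite{Kec} for analytic sets, and for the fact that the trees on $\N$ with an infinite branch form a complete analytic set~\cite[Theorem~27.1]{Kec}.

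\begin{lemma}\label{lem:analytic}
For finite alphabets, the relations of being a finitary factor and of being finitarily isomorphic are analytic.
\end{lemma}
\begin{proof}
A rule is a function $f$ which assigns to each pattern on a ball $B_r$ either an output symbol or a question mark. It defines a partial equivariant map $\varphi_f$, which at each site returns the first symbol that $f$ produces on the balls around that site. The rules form a compact metrizable space, and $(f,x)\mapsto\varphi_f(x)$ is a Borel map with Borel domain. Up to null sets, the finitary maps are exactly the maps $\varphi_f$ which are defined almost everywhere. The conditions that $\varphi_f$ is defined $\mu$-almost everywhere, that it sends $\mu$ to $\nu$, and that $\varphi_{f'}\circ\varphi_f$ is $\mu$-almost everywhere the identity are Borel in $(\mu,\nu,f,f')$.
\end{proof}

\step{Normal trees.}
Sequences of integers are added and compared coordinatewise, and $z|n$ denotes the first $n$ entries of $z$. A \textbf{normal tree} is a set $T$ of pairs $(u,s)\in\{0,1\}^n\times\N^n$, $n\ge1$, which is closed under passing to non-empty initial segments and under increasing $s$. Its \textbf{projection} is
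\[ p[T]:=\big\{z\in\{0,1\}^\N:\text{ for some }\beta\in\N^\N,\ (z|n,\beta|n)\in T\text{ for all }n\big\}. \]
We write $S\sim T$ if there is a $\beta\in\N^\N$ such that, for all $n$ and all $(u,s)$ of length $n$,
\begin{equation}\label{eq:sim}
(u,s)\in S\implies(u,s+\beta|n)\in T\qquad\text{and}\qquad(u,s)\in T\implies(u,s+\beta|n)\in S .
\end{equation}
The next lemma is from~\cite{LR,FLR}. We include its short proof.

\begin{lemma}\label{lem:LR}
Let $E$ be an analytic equivalence relation on $\{0,1\}^\N$. There is a continuous map $x\mapsto T_x$ into normal trees such that $p[T_x]$ is the $E$-class of $x$, and such that $x\,E\,y$ implies $T_x\sim T_y$.
\end{lemma}
\begin{proof}
Write $E$ as the projection of a tree $R_0$ of triples $(u,v,s)\in\{0,1\}^n\times\{0,1\}^n\times\N^n$. Let $R_1$ consist of the triples such that $u=v$, or $(u,v,t)\in R_0$ for some $t\le s$. Let $R_2$ consist of the triples for which there is a chain $u=u_0,u_1,\dots,u_{s_1}=v$ with $(u_{i-1},u_i,s)\in R_1$ for all $i$. By K\"onig's lemma and the transitivity of $E$, both trees project to $E$. The tree $R_2$ is closed under increasing $s$, and concatenating chains shows that $(u,v,s),(v,w,t)\in R_2$ implies $(u,w,s+t)\in R_2$. Put $T_x:=\{(u,s):(u,x|n,s)\in R_2\}$, where $n$ is the length of $u$. If $x\,E\,y$, then some $\beta$ makes both $(x,y,\beta)$ and $(y,x,\beta)$ branches of $R_2$, and this $\beta$ satisfies~\eqref{eq:sim}.
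\end{proof}

\section{A family of processes indexed by trees}\label{sec:construction}

Fix $h>0$. In this section we define a countable-valued \iid\ process $Y$ with $H(Y_e)=h$ and, for each normal tree $T$, a process $X^T$ isomorphic to $Y$. The construction has levels $\ell\in\N$. Each level is assigned a binary word $u_\ell$ of length $n_\ell\ge1$, in such a way that every non-empty word is assigned to infinitely many levels. When $\ell$ is understood, we drop it from the notation.

\subsection{Tokens}
Fix a level $\ell$. A \textbf{profile} is an element $s=(s_1,\dots,s_n)$ of $\Sigma:=\{0,\dots,\ell\}^n$. Put
\[ \|s\|:=s_1+\dots+s_n,\qquad w(s):=|\Sigma|^{n\ell-\|s\|},\qquad W:=\sum_{s\in\Sigma}w(s). \]
The set of \textbf{tokens} is $\cQ_\ell:=\Sigma\times\{1,\dots,2W\}$, and the profile of the token $(s,i)$ is $s$. Given a set $N\subset\Sigma$ containing $0$, let $\cQ[N]$ consist of the first $w(s)$ tokens of profile $s$ for each $s\in N\setminus\{0\}$, together with as many of the first tokens of profile $0$ as are needed to make $W$ tokens in total. For a normal tree $T$, define
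\[ N(T):=\{s\in\Sigma:(u_\ell,s)\notin T\}\qquad\text{and}\qquad\cQ_\ell(T):=\cQ[N(T)]. \]
The set $N(T)$ is closed under decreasing coordinates and contains every profile with a zero entry. The profiles of the tokens in $\cQ_\ell(T)$ are exactly the elements of $N(T)$.

\begin{lemma}\label{lem:tokens}
Suppose that $S$, $T$ and $\beta$ satisfy~\eqref{eq:sim}. Then there is a permutation $\pi_\ell$ of $\cQ_\ell$ which maps $\cQ_\ell(S)$ onto $\cQ_\ell(T)$ and changes the $k$-th entry of the profile of any token by at most $2\beta_k$.
\end{lemma}
\begin{proof}
Let $N:=N(S)\cap N(T)$. By symmetry, it suffices to map $\cQ[N(S)]$ onto $\cQ[N]$ by a permutation which changes $k$-th entries by at most $\beta_k$.

We define a map $g:N(S)\setminus\{0\}\to N$ which strictly decreases $\|\cdot\|$. For $s\in N\setminus\{0\}$, obtain $g(s)$ by lowering one positive entry of $s$ by one. For $s\in N(S)\setminus N$, let $g(s)_k:=\max\{s_k-\beta_k,0\}$. Clearly $g(s)\in N(S)$. If $(u_\ell,g(s))$ were in $T$, then $g(s)$ would have positive entries, so that $s=g(s)+\beta|n$, and~\eqref{eq:sim} would give $(u_\ell,s)\in S$. Hence $g(s)\in N$.

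For $s\in N(S)\setminus\{0\}$, let $f(s)$ be the sum of $w(t)$ over those $t\in N(S)\setminus N$ whose forward $g$-orbit contains $s$. If $s\notin N$, then $f(s)=w(s)$. If $s\in N$, then each such $t$ has $\|t\|>\|s\|$, so that $w(t)\le w(s)/|\Sigma|$, and therefore $f(s)\le w(s)$.

For every $s$, exchange $f(s)$ tokens of profile $s$ in $\cQ[N(S)]$ with tokens of profile $g(s)$ outside $\cQ[N(S)]$. These transpositions can be chosen disjoint, since there are at most $W$ of them and every profile has at least $W$ tokens outside $\cQ[N(S)]$. They empty the profiles in $N(S)\setminus N$, while inflow equals outflow at each profile in $N\setminus\{0\}$. The image of $\cQ[N(S)]$ thus has as many tokens of each profile as $\cQ[N]$. A permutation which preserves profiles completes the proof.
\end{proof}

\subsection{Markers, windows and strings}
Fix a large integer $a$. The \iid\ process $Y$ gives each site $v$ a \textbf{level} $M_v\in\{0,1,2,\dots\}$ and, independently, a \textbf{class} $C_v$. We have $\Pr(M_v=\ell)=q_\ell$ for $\ell\ge1$, and a site of level $\ell\ge1$ is called a \textbf{marker}. The classes and their probabilities are:
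\[
\begin{array}{lll}
\text{data class }k & (k\ge0) & 4\cdot2^{-k}/a,\\
\text{storage class }\ell & (\ell\ge1) & 4\cdot2^{-\ell}/a,\\
\text{test class }(k,j) & (k,j\ge1) & 2^{-2k-j}/(100a),
\end{array}
\]
with the remaining probability given to a void class. Each site also has a \textbf{bit}, which is fair at sites of data and test classes, and is $0$ at all other sites. A marker of level $\ell$ carries three more independent \textbf{labels}:
\begin{itemize}
\item a uniform token in $\cQ_\ell$;
\item a uniform \textbf{key} $\zeta\in\{0,1\}^{L_\ell}$;
\item a \textbf{checksum} $\Xi\in\{0,1\}^{L_\ell}$, which is set to $0$ with probability $\tau_\ell:=(3/4)^{L_\ell}$ and is otherwise uniform.
\end{itemize}
When $a$ and the numbers $L_\ell$ below are large, these variables have total entropy less than $h$. We add an independent finite-valued \textbf{filler} at each site so that $H(Y_e)=h$. The filler is never modified.

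\step{The parameters.}
Start with $K_0:=\{e\}$ and $r_0:=1$. At level $\ell$, make the following choices in order.
\begin{enumerate}[(1)]
\item A finite set $K_\ell$, which is a disjoint union of left translates of $K_{\ell-1}$, with $|K_\ell|\ge|B_{4r_{\ell-1}}|^2$.
\item A large multiple $L=L_\ell$ of $|K_\ell|$. We set $q_\ell:=L^{-3}$.
\item \textbf{Windows} $A_0,\dots,A_{n+1}$, each a disjoint union of left translates of $K_\ell$, of sizes
\[ |A_k|=a2^kL\quad(0\le k\le n),\qquad|A_{n+1}|=a2^\ell L . \]
Having chosen their shapes, we take $\rho=\rho_\ell\ge100r_{\ell-1}$ large and translate them so that $A_k\subset c_kB_\rho$, where
\begin{equation}\label{eq:centers}
|c_0|\ge100\rho\qquad\text{and}\qquad|c_{k+1}|\ge10|c_k| .
\end{equation}
\end{enumerate}
Let $A^\ell$ be the union of the windows, and put $r_\ell:=|c_{n+1}|+\rho$, so that $A^\ell\subset B_{r_\ell}$. We fix an ordering of $A^\ell$. For $\Gamma=\Z$ we take $K_\ell$ and all windows to be intervals. Since $|A^\ell|$ is proportional to $L$, we can take $L$ so large that
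\begin{equation}\label{eq:sparse}
|\cQ_\ell|\le L,\qquad|A^\ell|\ge|A^{\ell-1}|,\qquad|K_\ell|^4\,|A^\ell|^2q_\ell\le2^{-\ell-2},
\end{equation}
and that Lemma~\ref{lem:regular} below holds.

\step{Ownership.}
The \textbf{region} of a marker $g$ of level $\ell$ is $gA^\ell$, and its $k$-th window is $gA_k$. The decompositions fixed above give, for each $m\le\ell$, a partition of the region into translates of $K_m$, which we call \textbf{$m$-bricks}. These partitions are nested. We say that $g$ \textbf{owns} a site $v$ of its region if, for every $1\le m\le\ell$, the $m$-brick containing $v$ does not meet the region of any marker of level $m$ other than $g$. A site has at most one owner.

A site $v$ is \textbf{disturbed at level $m$} if $vK_m^{-1}K_m$ meets the region of a marker of level $m$. This event depends only on the levels in $vB_{2r_m}$, and by~\eqref{eq:sparse} it has probability at most
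\begin{equation}\label{eq:disturbed}
|K_m|^2|A^m|q_m\le2^{-m-2}.
\end{equation}
Note that any $m$-brick containing $v$ is a subset of $vK_m^{-1}K_m$.

\step{Strings and tests.}
Let $g$ be a marker of level $\ell$. A site in its $k$-th window is \textbf{eligible} if it is owned by $g$, is not disturbed at any level below $\ell$, and has data class $k$ (for $k\le n$) or storage class $\ell$ (for $k=n+1$). The \textbf{test sites} of $g$ are the sites it owns which, for some $1\le k\le n$, lie in its $k$-th window and have a test class $(k,j)$. We call $g$ \textbf{regular} if each of its windows has at least $L$ eligible sites and it has at most $L/50$ test sites.

\begin{lemma}\label{lem:regular}
If $L_\ell$ is large enough, then $\Pr(e\text{ is regular}\mid M_e=\ell)\ge1-2^{-\ell}$.
\end{lemma}
\begin{proof}
Another region of level $\ell$ meets $A^\ell$ with probability at most $|A^\ell|^2q_\ell\le2^{-\ell-2}$. If none does, then $e$ owns every site of $A^\ell$ which is not disturbed below level $\ell$. By~\eqref{eq:disturbed}, each window contains on average at least $3L$ such sites of the required class. The expected number of sites of a class $(k,j)$ in $A_k$, summed over $k$ and $j$, is at most $L/100$. The variances of all these counts are $O(L)$, with a constant depending only on $a$, $\ell$ and the earlier levels. Now apply Chebyshev's inequality.
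\end{proof}

Let $g$ be regular. The bits at the first $L$ eligible sites of its $k$-th window form its $k$-th \textbf{string} $\xi_k\in\{0,1\}^L$. We call $\xi_{n+1}$ the \textbf{storage string}; it is zero in $Y$. Strings are added modulo $2$.

Let $s$ be the profile of the token of $g$ and let $\zeta$ be its key. We say that $g$ is \textbf{matched} if, for every $i$, the bit at its $i$-th test site equals
\begin{equation}\label{eq:matched}
\begin{cases}\zeta_i&\text{if }j\le s_k,\\0&\text{if }j>s_k,\end{cases}\qquad\text{where $(k,j)$ is the class of that site.}
\end{equation}
Finally, $g$ is \textbf{$T$-active} if it is regular and matched, and its token belongs to $\cQ_\ell(T)$. All these notions depend only on the configuration in $gB_{3r_\ell}$.

\subsection{The processes}
Let $\Psi_T$ be the equivariant map which, at every $T$-active marker, copies $\xi_0$ into the storage string and then replaces $\xi_0$ by $\Xi+\xi_1+\dots+\xi_n$. Different markers act on disjoint sets of bits. We define
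\[ X^T:=\Psi_T(Y). \]
The map $\Psi_T$ does not change the \textbf{frame}, by which we mean the levels, classes, tokens, keys, fillers and the bits at sites of test classes. The frame determines the active markers and the positions of their strings. Thus $\Psi_T$ is undone by moving each storage string back, and so
\begin{equation}\label{eq:measiso}
X^T\text{ is measure-theoretically isomorphic to }Y.
\end{equation}

The law of $X^T$ given the frame is as follows. The active markers are independent of each other and of the remaining variables, which are distributed as in $Y$. At an active marker, the storage string is uniform and independent of the other strings, the checksum equals $\xi_0+\dots+\xi_n$, and
\begin{equation}\label{eq:law}
(\xi_0,\dots,\xi_n)\sim(1-\tau_\ell)\,\mathrm{Unif}+\tau_\ell\,\mathrm{Unif}\{\xi_0+\dots+\xi_n=0\}.
\end{equation}
This description is symmetric in $\xi_0,\dots,\xi_n$, and any $n$ of these strings are independent and uniform.

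\subsection{A criterion for being finitary}
A site cannot tell from a finite neighborhood that it is not owned by a marker of very high level. It can, however, tell that no such marker is going to change it.

A \textbf{property} $\cP$ is a condition on a single site which has positive probability and is independent of the levels, such as ``test class $(k,j)$ and bit $1$''. A site $v$ is \textbf{exposed to $\cP$ at level $\ell$} if it is owned by a marker $g$ of level $\ell$, and no site in the $\ell$-brick of $v$ is both owned by $g$ and has $\cP$. It is \textbf{$m$-guarded for $\cP$} if every left translate of $K_m$ containing $v$ contains a site which has $\cP$ and is not disturbed at any level up to $m$. The latter event depends only on the configuration in $vB_{3r_m}$.

\begin{lemma}\label{lem:guard}
A site which is $m$-guarded for $\cP$ is not exposed to $\cP$ at any level $\ell>m$. In an \iid\ process, the probability that $e$ is $m$-guarded for $\cP$ tends to $1$ as $m\to\infty$.
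\end{lemma}
\begin{proof}
Suppose that $v$ is $m$-guarded and is owned by a marker $g$ of level $\ell>m$. The $m$-brick of $v$ contains a site $v'$ which has $\cP$ and is not disturbed at levels up to $m$. For $m'\le m$, the $m'$-brick of $v'$ therefore meets no region of level $m'$. For $m<m'\le\ell$, the $m'$-brick of $v'$ is that of $v$. Hence $g$ owns $v'$, and $v$ is not exposed.

Let $p$ be the probability of $\cP$. By~\eqref{eq:disturbed}, a site has $\cP$ and is undisturbed below level $m$ with probability at least $3p/4$. These events are independent for sites at mutual distances greater than $4r_{m-1}$, and every translate of $K_m$ contains at least $|K_m|^{1/2}$ such sites. At most $|K_m|$ translates contain $e$. Thus $e$ fails to be $m$-guarded with probability at most
\[ |K_m|\,(1-3p/4)^{|K_m|^{1/2}}+|K_m|^4|A^m|q_m , \]
where the second term accounts for disturbances at level $m$. This tends to $0$.
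\end{proof}

The second assertion also applies to $X^T$ for properties of sites of test classes, since these depend only on the frame.

\begin{cor}\label{cor:finitary}
Consider a map in which each marker $g$, of level $\ell$ say, rewrites its own labels and some of the bits that it owns, as a function of the configuration in $gB_{3r_\ell}$. Suppose that it changes the bit at $v$ only if $v$ has storage class $\ell$, or $v$ is exposed at level $\ell$ to a property specified by the class of $v$. Then the map is finitary.
\end{cor}
\begin{proof}
The new labels of a marker of level $\ell$, and the new bit at a site of storage class $\ell$, are determined within distance $4r_\ell$. Any other site whose bit might change is almost surely $m$-guarded for some $m$. Only markers of level at most $m$ can then change its bit, and so the new bit is determined within distance $4r_m$.
\end{proof}

\section{Finitary codings and isomorphisms}\label{sec:positive}

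The map $\Psi_T$ is not covered by Corollary~\ref{cor:finitary}, since nothing near a site of $\xi_0$ warns that it may be changed. We can nevertheless produce its output finitarily, using extra randomness.

\begin{prop}\label{prop:ffiid}
For every normal tree $T$, the process $X^T$ is a finitary factor of a finite-valued \iid\ process.
\end{prop}
\begin{proof}
Enlarge $Y$ by giving each site an extra fair bit and a variable $J_v\in\{0,1\}$ with $\Pr(J_v=0)=(3/4)^{1/a}$. Give each marker of level $\ell$ a further $aL_\ell$ spare copies of $J_e$. The enlarged process is \iid\ and has finite entropy.

A marker inspects $J$ at all the sites that it owns in its $0$-th window, and then as many of its spare copies as are needed to inspect $aL_\ell$ variables in total. It \emph{fires} if all of them are zero. Given $Y$, the markers fire independently, each with probability $\tau_\ell$.

At every $T$-active marker, do the following. If it fires, replace $\xi_0$ by $\xi_1+\dots+\xi_n$. Whether or not it fires, then set its checksum to the sum of the current strings $\xi_0,\dots,\xi_n$, and fill its storage string with the extra fair bits at those sites. By~\eqref{eq:law}, the result has the law of $X^T$. A site of $\xi_0$ is changed only if it is exposed to the property $J_v=1$, so the map is finitary by Corollary~\ref{cor:finitary}. Theorem~\ref{thm:iid} allows us to replace the source by a finite-valued one.
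\end{proof}

\begin{prop}\label{prop:iso}
If $S\sim T$, then $X^S$ and $X^T$ are finitarily isomorphic.
\end{prop}
\begin{proof}
Let $\beta$ satisfy~\eqref{eq:sim} and let $\pi_\ell$ be given by Lemma~\ref{lem:tokens}. Define a map $\Theta$ as follows. At every regular matched marker of level $\ell$, replace the token $t$ by $\pi_\ell(t)$, and rewrite the bits at the test sites according to~\eqref{eq:matched} for the new token and the same key.

Given the levels and classes, $\Theta$ applies a permutation to the triple consisting of the token, the key and the test bits of each regular marker. These triples are independent and uniform in $Y$, so $\Theta$ preserves the law of $Y$. A marker is $S$-active before applying $\Theta$ exactly when it is $T$-active afterwards, and $\Theta$ does not touch strings or checksums. Hence $\Theta\circ\Psi_S=\Psi_T\circ\Theta$, so that $\Theta$ maps $X^S$ to $X^T$. Its inverse is the map of the same form defined by the permutations $\pi_\ell^{-1}$.

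Suppose that $\Theta$ changes the bit at a test site $v$ of class $(k,j)$, and let $s$ and $s'$ be the old and new profiles of its owner. Then $\min\{s_k,s'_k\}<j$, and so $s_k<j+2\beta_k$. By~\eqref{eq:matched}, $v$ is exposed to the property ``test class $(k,j+2\beta_k)$ and bit $1$''. Corollary~\ref{cor:finitary} shows that $\Theta$ is finitary, and the same argument applies to its inverse.
\end{proof}

Let $T_\infty$ denote the normal tree consisting of all pairs $(u,s)$.

\begin{prop}\label{prop:full}
The process $X^{T_\infty}$ is finitarily isomorphic to $Y$.
\end{prop}
\begin{proof}
The profile $s$ of a $T_\infty$-active marker has a zero entry. Let $k\ge1$ be the first index with $s_k=0$. Modify $\Psi_{T_\infty}$ by letting $\xi_k$ play the role of $\xi_0$ at this marker: copy $\xi_k$ into storage, and replace it by $\Xi+\sum_{0\le i\le n,\,i\ne k}\xi_i$. By the symmetry of~\eqref{eq:law}, the modified map still sends $Y$ to a process with the law of $X^{T_\infty}$, and it is still invertible. Since $s_k=0$, all the test bits of the marker in its $k$-th window vanish. Thus every site of $\xi_k$ is exposed to the property ``test class $(k,1)$ and bit $1$''. By Corollary~\ref{cor:finitary}, the map and its inverse are finitary.
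\end{proof}

\section{An obstruction to finitary isomorphism}\label{sec:negative}

In this section we prove the following.

\begin{prop}\label{prop:obstruction}
Let $S$ and $T$ be normal trees and let $\varphi$ be a finitary factor map from $X^S$ to $X^T$. Suppose that $\varphi$ is a measure-theoretic isomorphism, or that $\Gamma=\Z$. Then $p[T]\subset p[S]$.
\end{prop}

We write $X:=X^S$ and $\tilde X:=\varphi(X)$. For $k\ge0$, define a factor $Z^k$ of $X$ with values in $\{0,1,\star\}$ as follows. If $v$ has data class $k$ and is not disturbed at any level, then $Z^k_v$ is the bit of $X$ at $v$. Otherwise $Z^k_v:=\star$.

The proof rests on three lemmas. The first says that $Z^k$ can be approximately read from $\tilde X$. The second says that typical-looking windows of $X$ contain strings summing to zero with probability at least $2^{-0.45L}$. The third says that typical-looking windows of $\tilde X$ are essentially independent.

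\begin{lemma}\label{lem:predict}
Let $Z$ be a finite-valued factor of $X$ and let $\delta>0$. There are finite sets $e\in D\subset F\subset\Gamma$, a truncation $\bar X$ of $\tilde X$, and a map $\Lambda$ which assigns to each pattern of $\bar X$ on $F$ a set of at most $2^{\delta|D|}$ patterns on $D$, such that
\[ \Pr\big(Z_D\in\Lambda(\bar X_F)\big)>1-\delta . \]
Moreover, either $D=\{e\}$, or $\Gamma=\Z$ and $D$ is an interval.
\end{lemma}
\begin{proof}
If $\varphi$ is an isomorphism, then $Z_e$ is a measurable function of $\tilde X$. It therefore agrees, with probability greater than $1-\delta$, with a function of finitely many coordinates of a truncation, and we take $D=\{e\}$.

Suppose that $\Gamma=\Z$. By~\eqref{eq:measiso}, both $X$ and $\tilde X$ have entropy $h$. Choose a truncation with $h(\bar X)>h-\delta^2$. Since $(Z,\bar X)$ is a factor of $X$, we have $h(Z,\bar X)-h(\bar X)<\delta^2$. Hence $H(Z_D\mid\bar X_D)<\delta^2|D|$ for a long interval $D$. Take $F=D$, and let $\Lambda(\bar X_D)$ consist of the patterns whose conditional probability is at least $2^{-\delta|D|}$. The bound follows from Markov's inequality.
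\end{proof}

In the next two lemmas, a word $u\in\{0,1\}^n$ is fixed and $\ell\to\infty$ along the levels with $u_\ell=u$. The windows $A_0,\dots,A_n$ and the length $L$ are those of level $\ell$.

\begin{lemma}\label{lem:plant}
Let $s\in\N^n$ satisfy $(u,s)\notin S$, and let $R\ge1$. For large $\ell$, there is a random configuration $X^*$ such that:
\begin{enumerate}[(i)]
\item $\Pr(X^*\in\cdot\,)\le2^{0.45L}\,\Pr(X\in\cdot\,)$.
\item In $X^*$, the site $e$ is a regular marker of level $\ell$. Its strings satisfy $\xi_0+\dots+\xi_n=0$, and $\xi_0$ is uniform.
\item For each $0\le k\le n$, there is a coupling of $X^*$ and $X$ under which the following holds with probability $1-o(1)$. The two configurations agree on $A_kB_R$, except, when $k\ge1$, in the bits at sites of test classes $(k,j)$ with $j>s_k$. Moreover, the string $\xi_k$ of $X^*$ consists of the first $L$ letters of $Z^k$ on $A_k$ which differ from $\star$.
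\end{enumerate}
\end{lemma}
\begin{proof}
For large $\ell$, the set $\cQ_\ell(S)$ contains a token $t$ of profile $s$. Sample the levels and classes conditioned on $e$ being a regular marker of level $\ell$. Given these, sample the rest of $Y$ conditioned on $e$ having token $t$, being matched, and having checksum $0$. Call the result $Y^*$ and put $X^*:=\Psi_S(Y^*)$.

The first conditioning has probability at least $q_\ell/2$. The second has conditional probability at least $|\cQ_\ell|^{-1}2^{-L/50}\tau_\ell$. The product is at least $\frac12L^{-4}2^{-L/50}(3/4)^L$, which exceeds $2^{-0.45L}$ for large $\ell$ since $\log(4/3)<0.42$. This gives (i). Since $e$ is $S$-active and its checksum is $0$, we also have (ii).

For (iii), Lemma~\ref{lem:regular} allows us to couple the levels and classes of $X^*$ and $X$ so that, with probability $1-o(1)$, they agree away from $e$ and $e$ has level less than $\ell$ in $X$. By~\eqref{eq:centers}, $e$ is too far from $A_kB_R$ to affect any marker of level below $\ell$ whose region meets this set. By~\eqref{eq:sparse}, the probability that some site of $A_kB_R$ is disturbed in $X$ at a level $m\ge\ell$ is at most
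\[ \sum_{m\ge\ell}|B_R|\,|A^\ell|\,|K_m|^2|A^m|q_m=o(1). \]
Assume that these unlikely events do not occur. Then the eligible sites of $A_k$ in $X^*$ are exactly the sites of $A_k$ where $Z^k\ne\star$. Given the levels and classes, the markers of level below $\ell$ act in the same way on $A_kB_R$ in both configurations. The only other marker which acts there is $e$, in $X^*$.

It remains to compare the bits that $e$ owns in $A_kB_R$, which for large $\ell$ meets no other window of $e$. The single string $\xi_k$ is uniform. The test bits with $j\le s_k$ are distinct bits of the key, which is still uniform after the conditioning and is stored outside $A_kB_R$. So all these bits are fair and independent of the other variables in $A_kB_R$, as they are in $X$. Only the test bits with $j>s_k$ are distributed differently, and (iii) follows.
\end{proof}

Let $X^{T,<\ell}$ be the process obtained from $Y$ as $X^T$ is, except that only markers of level below $\ell$ act. Its value at $v$ is determined by $Y$ on $vB_{4r_{\ell-1}}$. Given $\beta\in\N^\N$, define properties
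\[ \cP_k:=\text{``test class $(k,\beta_k)$ and bit $1$''}\quad(k\ge1),\qquad\cP_0:=\cP_1 . \]

\begin{lemma}\label{lem:compare}
Suppose that $(u,\beta|n)\in T$. Fix a truncation, finite sets $F_0,\dots,F_n\subset\Gamma$ and integers $m_0,\dots,m_n$. Put $I_k:=A_kF_k$ and $I:=I_0\cup\dots\cup I_n$. Let $\cG$ be the event that, for each $0\le k\le n$, at most $L/4$ sites of $I_k$ are not $m_k$-guarded for $\cP_k$. Then for all large $\ell$, and every event $\cH$ which depends only on the truncated configuration in $I$,
\[ \Pr(X^T\in\cG\cap\cH)\le2\,\Pr(X^{T,<\ell}\in\cH). \]
\end{lemma}
\begin{proof}
Call a marker \emph{high} if it is $T$-active and has level at least $\ell$. Condition on all of $Y$ except for the strings and checksums of the high markers. This determines the frame, and hence whether $\cG$ occurs; assume that it does. For large $\ell$, the truncation merges all symbols which have level at least $\ell$ or a storage class at least $\ell$. Thus $\cH$ does not see the checksums or the storage strings of high markers. It remains to compare the laws of their other strings inside $I$. These strings are independent for different markers. They are uniform in $X^{T,<\ell}$ and have the law~\eqref{eq:law} in $X^T$.

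For a high marker $g$ of level $\ell'$, let $\kappa(g)$ be the number of indices $i$ such that the $i$-th site of each of its strings $\xi_0,\dots,\xi_{n_{\ell'}}$ lies in $I$. Under~\eqref{eq:law}, the bits of these strings which lie in $I$ are exactly uniform if $\kappa(g)=0$. In general, their density with respect to the uniform law is at most $1+\tau_{\ell'}2^{\kappa(g)}$.

\step{The position of $g$.}
Suppose that $\kappa(g)>0$, so that all the windows of $g$ other than the storage window meet $I$. For large $\ell$ we have $I_k\subset c_kB_{2\rho}$ and $I\subset B_{2r_\ell}$. Two windows of a marker of level above $\ell$ are more than $100r_\ell$ apart, and so $g$ has level $\ell$. By~\eqref{eq:centers},
\begin{equation}\label{eq:dist}
0.9|c_j|\le d(c_i,c_j)\le1.1|c_j|\quad\text{and}\quad|c_j|\ge1000\rho\qquad\text{for }i<j .
\end{equation}
Hence each window $gA_k$ with $k\le n$ meets exactly one of the sets $I_0,\dots,I_n$, say $I_{\sigma(k)}$, and $d(gc_k,c_{\sigma(k)})\le3\rho$. By left-invariance,
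\[ |d(c_i,c_j)-d(c_{\sigma(i)},c_{\sigma(j)})|\le6\rho . \]
Together with~\eqref{eq:dist}, this shows that $\sigma$ is injective and that $\max\{\sigma(i),\sigma(j)\}=\max\{i,j\}$ for $i\ne j$. It follows that $\{\sigma(0),\sigma(1)\}=\{0,1\}$ and that $\sigma(k)=k$ for $k\ge2$. In all cases, $\cP_{\sigma(k)}=\cP_k$.

\step{The size of $\kappa(g)$.}
The profile $s$ of $g$ satisfies $(u,s)\notin T$. Since $(u,\beta|n)\in T$ and $T$ is normal, $s_k<\beta_k$ for some $1\le k\le n$. As $g$ is matched, every site of its string $\xi_k$ is exposed to $\cP_k$ at level $\ell$. By Lemma~\ref{lem:guard}, when $\ell$ is large, none of these sites is $m_{\sigma(k)}$-guarded for $\cP_{\sigma(k)}$. At least $\kappa(g)$ of them lie in $I_{\sigma(k)}$, and so $\cG$ implies that $\kappa(g)\le L/4$.

\medskip
Each marker with $\kappa(g)>0$ therefore contributes a factor of at most $1+(3/4)^L2^{L/4}\le1+0.9^L$ to the density. Each of them owns a site of $I$, so there are at most $|I|=O(L)$ of them. The total density is at most $2$ for large $\ell$.
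\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
Let $z\in p[T]$, and choose $\beta$ with $(z|n,\beta|n)\in T$ for all $n$. We use $\varphi$ to construct a sequence $\gamma\in\N^\N$, and then show that $(z|n,\gamma|n)\in S$ for all $n$.

\step{The construction of $\gamma$.}
For each $k\ge0$, choose $\delta_k\in(0,\frac14)$ such that
\begin{equation}\label{eq:delta}
\big(H(2\delta_k)+5\delta_k\big)\,a2^k\le2^{-k}/200 ,
\end{equation}
where $H$ is the binary entropy function. Apply Lemma~\ref{lem:predict} to $Z^k$ and $\delta_k$ to obtain $D_k$, $F_k$, a truncation $\bar X^k$ and a map $\Lambda_k$. Given integers $m_k$, $R_k$ and $\gamma_k$, call a site $v$ \emph{$k$-stable} if:
\begin{enumerate}[(a)]
\item Every site of $vF_k$ is $m_k$-guarded for $\cP_k$ in $\tilde X$.
\item The restriction of $X$ to $vB_{R_k}$ determines the restriction of $\tilde X$ to $vF_kB_{3r_{m_k}}$.
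\item In $X$, no site of $vB_{R_k}$ has a test class $(k,j)$ with $j>\gamma_k$.
\end{enumerate}
Condition (c) is vacuous for $k=0$. We choose $m_k$ using Lemma~\ref{lem:guard}, then $R_k$ using that $\varphi$ is finitary, and then $\gamma_k$, so that
\begin{equation}\label{eq:stable}
\Pr(e\text{ is not $k$-stable})<\delta_k/|F_k| .
\end{equation}
None of these choices depends on $n$ or $\ell$. Put $\gamma:=(\gamma_1,\gamma_2,\dots)$.

Suppose, towards a contradiction, that $(z|n,\gamma|n)\notin S$ for some $n$. Let $\ell\to\infty$ along the levels with $u_\ell=z|n$. Let $X^*$ be given by Lemma~\ref{lem:plant} with $s=\gamma|n$ and $R=\max_{k\le n}R_k$. Its law is absolutely continuous with respect to that of $X$, so that $\tilde X^*:=\varphi(X^*)$ is defined. Let $I_k$ and $\cG$ be as in Lemma~\ref{lem:compare}.

\step{Lists of strings.}
Fix $k\le n$. Pack $A_k$ with disjoint translates $vD_k$, which we call cells, leaving fewer than $|D_k|$ sites uncovered. Given a configuration $y$, consider the words in $\{0,1,\star\}^{A_k}$ whose pattern on $vD_k$ belongs to the set that $\Lambda_k$ assigns to the truncation of $y$ on $vF_k$, for all but at most $2\delta_k|A_k|/|D_k|$ of the cells. From each such word having at least $L$ letters other than $\star$, read off the first $L$ of these letters. Let $\cL_k(y)\subset\{0,1\}^L$ be the set of resulting strings. It depends only on the truncation of $y$ on $I_k$.

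To bound its size, choose the exceptional cells, the letters in the exceptional cells and the uncovered sites, and the patterns in the other cells. Using~\eqref{eq:delta}, for large $\ell$,
\begin{equation}\label{eq:list}
|\cL_k(y)|\le2^{H(2\delta_k)|A_k|}\cdot3^{2\delta_k|A_k|+|D_k|}\cdot2^{\delta_k|A_k|}\le2^{2^{-k}L/200}.
\end{equation}

\step{The windows of $\tilde X^*$.}
Use the coupling of Lemma~\ref{lem:plant}(iii) for this $k$. By~\eqref{eq:stable} and the law of large numbers, with probability $1-o(1)$, at most $\delta_k|A_k|/|F_k|$ sites of $A_k$ are not $k$-stable. Similarly, with probability $1-o(1)$, the prediction of $Z^k$ from $\tilde X$ fails on at most $\delta_k|A_k|/|D_k|$ cells.

Suppose that these two events occur and that the coupling succeeds. If $v\in A_k$ is $k$-stable, then $X^*$ and $X$ agree on $vB_{R_k}$ by (c). Hence $\tilde X^*$ and $\tilde X$ agree on $vF_kB_{3r_{m_k}}$ by (b). This has two consequences. First, by (a), at most $\delta_k|A_k|\le L/4$ sites of $I_k$ are not $m_k$-guarded for $\cP_k$ in $\tilde X^*$. Second, since $|D_k|\le|F_k|$, the prediction of $Z^k$ made from $\tilde X^*$ fails on at most $2\delta_k|A_k|/|D_k|$ cells, so that $\xi_k\in\cL_k(\tilde X^*)$.

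Both consequences concern $X^*$ alone. Combining them over $k\le n$, we get
\begin{equation}\label{eq:star}
\Pr\big(\tilde X^*\in\cG\text{ and }\xi_k\in\cL_k(\tilde X^*)\text{ for all }0\le k\le n\big)=1-o(1).
\end{equation}

\step{The contradiction.}
Call a string $x\in\{0,1\}^L$ \emph{common} if $\Pr(x\in\cL_0(X^{T,<\ell}))>2^{-0.9L}$. By~\eqref{eq:list}, there are at most $2^{0.905L}$ common strings. Since $\xi_0$ is uniform, it is common with probability $o(1)$. Let $\cH$ be the set of configurations $y$ for which there are strings $x_k\in\cL_k(y)$, $0\le k\le n$, such that $x_0$ is not common and $x_0+\dots+x_n=0$. By~\eqref{eq:star} and Lemma~\ref{lem:plant}(ii), we have $\tilde X^*\in\cG\cap\cH$ with probability $1-o(1)$. As $\tilde X$ has the law of $X^T$, Lemma~\ref{lem:plant}(i) gives, for large $\ell$,
\[ \Pr(X^T\in\cG\cap\cH)\ge\tfrac12\cdot2^{-0.45L}. \]

On the other hand, the distance from $I_0$ to $I_1\cup\dots\cup I_n$ exceeds $8r_{\ell-1}$ by~\eqref{eq:dist}. The restrictions of $X^{T,<\ell}$ to these two sets are therefore independent. Given the second restriction, there are at most $2^{L/200}$ possible values of $x_1+\dots+x_n$, by~\eqref{eq:list}. Each value which is not common belongs to $\cL_0(X^{T,<\ell})$ with probability at most $2^{-0.9L}$. By Lemma~\ref{lem:compare}, applied with a truncation which refines $\bar X^0,\dots,\bar X^n$,
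\[ \Pr(X^T\in\cG\cap\cH)\le2\,\Pr(X^{T,<\ell}\in\cH)\le2\cdot2^{-0.895L}. \]
The last two displays are incompatible for large $\ell$. Hence $(z|n,\gamma|n)\in S$ for all $n$, and $z\in p[S]$.
\end{proof}

\section{Completing the proofs of Theorems~\ref{thm:main} and~\ref{thm:nonborel}}\label{sec:proofs}

We carry out the construction with $h:=H(U_e)$. By Theorem~\ref{thm:iid}, $Y$ is finitarily isomorphic to $U$.

It remains to pass to a finite alphabet. Write $Y=(V,b)$, where $b$ is the process of bits and $V$ consists of all the other coordinates. Since $\Psi_T$ changes only bits, we have $X^T=(V,b^T)$, where the \iid\ process $V$ does not depend on $T$. By Theorem~\ref{thm:iid}, there is a finitary isomorphism $\Phi$ from $V$ to an \iid\ process with a finite alphabet $\cA_0$. Put
\[ \cA:=\cA_0\times\{0,1\}\qquad\text{and}\qquad\hat X^T:=(\Phi(V),b^T). \]
Then $\hat X^T$ is finitarily isomorphic to $X^T$. By Proposition~\ref{prop:ffiid} and~\eqref{eq:measiso}, it satisfies condition (i) of Theorem~\ref{thm:main}.

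The map $T\mapsto\hat X^T$ into $\cM(\cA)$ is continuous. Indeed, the sets $\cQ_1(T),\dots,\cQ_m(T)$ depend on finitely many nodes of $T$. If two trees $S$ and $T$ agree on these nodes, then
\[ \Pr\big(\hat X^S_e\ne\hat X^T_e\big)\le\sum_{\ell>m}|A^\ell|q_\ell\le2^{-m}. \]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every Polish space admits a Borel embedding into $\{0,1\}^\N$. Extending $E$ by equality off the image, we may assume that $E$ is a relation on $\{0,1\}^\N$. Let $T_x$ be given by Lemma~\ref{lem:LR}, and put $X^x:=\hat X^{T_x}$.

If $x\,E\,y$, then $T_x\sim T_y$, and Proposition~\ref{prop:iso} shows that $X^x$ and $X^y$ are finitarily isomorphic. Conversely, suppose that they are finitarily isomorphic, or merely, when $\Gamma=\Z$, that $X^y$ is a finitary factor of $X^x$. Proposition~\ref{prop:obstruction} gives $y\in p[T_y]\subset p[T_x]$, which means that $x\,E\,y$. Finally, finitary isomorphism is analytic by Lemma~\ref{lem:analytic}.
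\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonborel}]
Given a tree $R$ on $\N$, let $T_R$ consist of the pairs $(u,s)$ such that $s\ge t$ for some $t\in R$ of the same length. This is a normal tree which depends continuously on $R$. Put $X^R:=\hat X^{T_R}$.

If $R$ has an infinite branch $\beta$, then~\eqref{eq:sim} holds for $T_R$, $T_\infty$ and $\beta$. By Propositions~\ref{prop:iso} and~\ref{prop:full}, $X^R$ is finitarily isomorphic to $Y$, and hence to $U$.

If $R$ has no infinite branch, then $p[T_R]$ is empty by K\"onig's lemma, whereas $p[T_\infty]=\{0,1\}^\N$. Since $U$ is finitarily isomorphic to $X^{T_\infty}$, Proposition~\ref{prop:obstruction} shows that $X^R$ is not finitarily isomorphic to $U$, and that for $\Gamma=\Z$ it does not have $U$ as a finitary factor.

The two sets in the statement are analytic by Lemma~\ref{lem:analytic}, and we have reduced a complete analytic set to each of them.
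\end{proof}

\section{Further remarks and open problems}\label{sec:open}

\subsection{Coding radius}
Gabor's counterexample has a coding whose radius has exponential tails. We have made no attempt to control the coding radius in Proposition~\ref{prop:ffiid}. Our anomalies have probability $2^{-O(L)}$ but involve windows of total size $2^nL$ with $n$ unbounded, so a different construction seems to be needed for the following.

\begin{quest}
Can the processes in Theorem~\ref{thm:main}, for $\Gamma=\Z$, be chosen to have codings with exponential tails?
\end{quest}

\subsection{Markov random fields}
Theorem~\ref{thm:nonborel} rules out a Borel criterion for general processes, but it does not rule one out for special classes. Our processes rely on direct interactions between windows at unbounded distances, which a Markov random field does not have.

\begin{quest}
Let $X$ be a finite-valued Markov random field on $\Z^d$ which is a finitary factor of an \iid\ process. Must $X$ be finitarily isomorphic to an \iid\ process?
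\end{quest}

\subsection{The factor relation}
For $\Gamma=\Z$, our results show that the equivalence relation induced by the finitary factor quasi-order is complete. We have not shown the corresponding statement for the quasi-order itself.

\begin{quest}
Is the relation of being a finitary factor a complete analytic quasi-order on finite-valued $\Z$-processes?
\end{quest}

\end{document}
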